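\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}

\begin{document}

\title{Distributed Resolvability in $E_{\gamma}$ and a Single-Letter Formula for Exact Common Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much common randomness two terminals need in order to generate i.i.d.~copies of a finite joint distribution $\pi_{XY}$ exactly. This rate, the exact common information, equals the minimum over Markov chains $X-U-Y$ of $\max\mathbb{E}\log\frac{1}{\pi(X',Y')}-H(X,Y|U)$, where the maximum is over couplings in which $(U,X')$ and $(U,Y')$ are distributed as $(U,X)$ and $(U,Y)$. The upper bound of Yu and Tan is thus tight for every finite source. The proof combines a one-shot resolvability bound in $E_{\gamma}$, valid for all thresholds at once, with a converse based on a coupling that reads the two sequences in opposite directions. The same two bounds give single-letter formulas for the R\'enyi common information of every order in $(1,\infty]$, for the least R\'enyi divergence attainable at any rate, and for the rate region of exact channel synthesis.
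\end{abstract}

\section{Introduction}
Two terminals that share a random index and otherwise act independently produce a mixture of product distributions. Wyner \cite{wyner} showed that such a mixture can approximate $\pi_{XY}^{\otimes n}$ when the rate of the index exceeds
\begin{align}\label{e_wyner}
C(\pi):=\min_{X-U-Y}I(U;X,Y).
\end{align}
His argument led to the theory of resolvability \cite{hv} and to channel synthesis \cite{cuff}. In 2014 Kumar, Li and El Gamal \cite{kle} required the mixture to equal $\pi_{XY}^{\otimes n}$. They expressed the least entropy rate of the index, the \emph{exact common information}, as a limit over blocklengths, and left its evaluation open. Conditions under which it equals $C(\pi)$ were given in \cite{kle}\cite{vk}.

The strongest results known to us are due to Yu and Tan. In \cite{yt_exact} they identified exact common information with common information in the R\'enyi divergence of order $\infty$, and proved single-letter upper and lower bounds. The bounds meet for the doubly symmetric binary source, where they exceed $C(\pi)$, and for sources whose upper bound reduces to $C(\pi)$. A similar gap remains in their bounds for exact channel synthesis \cite{yt_syn} and for R\'enyi common information \cite{yt_renyi}, where the upper bound covers the orders in $(1,2]\cup\{\infty\}$. The monograph \cite{yt_book} surveys these results and the questions they leave open.

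In this paper we close all three gaps for arbitrary finite alphabets. We state our achievability bound in the framework of Liu, Cuff and Verd\'u \cite{lcv}: require only that the synthesized distribution lie below $\gamma$ times the target, and measure the excess by $E_{\gamma}$. With $\gamma$ exponentially large, they found that the codewords need not induce the target, and obtained the threshold exponent $D(Q_X\|\pi_X)+[I(U;X)-R]^+$. This viewpoint suits our problems because R\'enyi divergences of order above one are determined by integrals of $E_{\gamma}$ over $\gamma$, while exact synthesis follows from $E_{\gamma}=0$ with $\gamma$ near one. We prove a version of their one-shot bound that can be integrated over $\gamma$, and a two-terminal counterpart of their formula.

The main new step is the converse. It bounds the excess information from below by evaluating it under a coupling of the two terminals' outputs. We build this coupling by reading $X^n$ forward and $Y^n$ backward. The parts already read by the two terminals then stay conditionally independent, and nothing is lost in passing to a single letter.

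Two applications follow. The first gives the exact and the R\'enyi common information, and characterizes the sources for which they equal $C(\pi)$. The second gives the tradeoff between communication and shared randomness in exact channel synthesis. Achievability for the two exact problems and for orders in $(1,2]\cup\{\infty\}$ is due to Yu and Tan, and is rederived here for completeness. To our knowledge the matching converses, achievability for orders in $(2,\infty)$, and the formula for arbitrary rates are new.

\section{Preliminaries}
All alphabets are finite and logarithms are natural. We fix an order $\alpha\in(1,\infty]$ and write
\begin{align}
\lambda:=\frac{1}{\alpha-1},\qquad \beta:=1+\lambda,
\end{align}
so that $\lambda=0$ and $\beta=1$ when $\alpha=\infty$.

\subsection{The $E_{\gamma}$ Metric and R\'enyi Divergence}
For a distribution $\pi$, a nonnegative measure $P\ll\pi$ and $\gamma>0$, let
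\begin{align}
E_{\gamma}(P\|\pi):=\sum_z[P(z)-\gamma\pi(z)]^+.
\end{align}
Let $\|P\|_{\alpha}$ denote the $L^{\alpha}(\pi)$ norm of the density $P/\pi$. When $P$ is a probability distribution, the R\'enyi divergence is
\begin{align}
D_{\alpha}(P\|\pi):=\beta\log\|P\|_{\alpha}.
\end{align}
We have $\|P\|_{\infty}\le\gamma$ iff $E_{\gamma}(P\|\pi)=0$. For finite $\alpha$, integrating term by term gives (cf.~\cite{sv})
\begin{align}\label{e_int}
\|P\|_{\alpha}^{\alpha}=\alpha(\alpha-1)\int_0^{\infty}E_{\gamma}(P\|\pi)\,\gamma^{\alpha-2}\,{\rm d}\gamma.
\end{align}

\subsection{Couplings and Single-Letter Quantities}
Fix $\pi=\pi_{XY}$ on $\mc{X}\times\mc{Y}$. Let $\mc{M}$ be the set of distributions $Q=Q_UQ_{X|U}Q_{Y|U}$ with $Q_{XY}\ll\pi$, where $U$ has any finite alphabet. Let $\mc{M}(\pi)$ consist of those with $Q_{XY}=\pi$. The \emph{couplings} of $Q$ form the set
\begin{align}
\mc{C}(Q):=\{K_{UXY}:K_{UX}=Q_{UX},~K_{UY}=Q_{UY}\}.
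\end{align}
Every $K\in\mc{C}(Q)$ satisfies $K\ll Q$ and $D(K\|Q)=I_K(X;Y|U)$. Define
\begin{align}
\Psi_{\alpha}(Q)&:=\max_{K\in\mc{C}(Q)}\Big\{\mathbb{E}_K\log\frac{1}{\pi(X,Y)}-\lambda D(K\|Q)\Big\}\nonumber\\
&\qquad-H_Q(X|U)-H_Q(Y|U),\label{e_psi}\\
\Gamma_{\alpha}(\pi)&:=\min_{Q\in\mc{M}(\pi)}\Psi_{\alpha}(Q).\label{e_gamma}
\end{align}
The quantity $\Gamma_{\alpha}$ is the expression in the upper bounds of \cite{yt_exact}\cite{yt_renyi}. For a rate $R\ge0$ we also need
\begin{align}
\Phi_{\alpha}(Q)&:=\max_{K\in\mc{C}(Q)}\{D(K_{XY}\|\pi)-\beta D(K\|Q)\},\\
F_{\alpha}(Q,R)&:=\max_{K\in\mc{C}(Q)}\big\{D(K_{XY}\|\pi)-\beta D(K\|Q)\nonumber\\
&\qquad\qquad\quad+[I_K(U;X,Y)-R]^+\big\}.\label{e_F}
\end{align}

\begin{prop}\label{prop}
\begin{enumerate}
\item For $Q\in\mc{M}$ we have $\Phi_{\alpha}(Q)\ge D(Q_{XY}\|\pi)$ and
\begin{align}\label{e_max}
F_{\alpha}(Q,R)=\max\{\Phi_{\alpha}(Q),\,\Psi_{\alpha}(Q)-R\}.
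\end{align}
\item The set of triples $(Q_{XY},H_Q(X|U),\Psi_{\alpha}(Q))$, $Q\in\mc{M}$, is compact. Each of its points is attained with $|\mc{U}|\le|\mc{X}||\mc{Y}|+2$.
\item If $Q\in\mc{M}(\pi)$, then $\Psi_{\alpha}(Q)\ge I_Q(U;X,Y)$. Equality holds iff, for each $u$ with $Q_U(u)>0$, the matrix $\pi$ has rank one on the rectangle ${\rm supp}\,Q_{X|U=u}\times{\rm supp}\,Q_{Y|U=u}$.
\end{enumerate}
\end{prop}
\begin{proof}
1) Taking $K=Q$ gives the inequality. Formula \eqref{e_max} follows from the identity
\begin{align*}
&D(K_{XY}\|\pi)+I_K(U;X,Y)-I_K(X;Y|U)\\
&\quad=\mathbb{E}_K\log\frac{1}{\pi(X,Y)}-H_Q(X|U)-H_Q(Y|U).
\end{align*}

2) The maximum in \eqref{e_psi} separates over $u$, so that $\Psi_{\alpha}(Q)=\sum_uQ_U(u)\psi(Q_{X|U=u},Q_{Y|U=u})$, where
\begin{align*}
\psi(p,q):=\max_{\kappa}\Big\{\mathbb{E}_{\kappa}\log\frac1{\pi}-\lambda I_{\kappa}(X;Y)\Big\}-H(p)-H(q)
\end{align*}
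and $\kappa$ has marginals $p,q$. The pairs with $p\times q\ll\pi$ form a compact set. On it $\psi$ is continuous. Indeed, the objective is uniformly continuous in $\kappa\ll\pi$, and any coupling of $(p,q)$ is within $\ell_1$ distance $|p-p'|_1+|q-q'|_1$ of a coupling of $(p',q')$. The set of triples is therefore the convex hull of the compact set $\{(p\times q,H(p),\psi(p,q))\}$, which has dimension at most $|\mc{X}||\mc{Y}|+1$. Apply Carath\'eodory's theorem.

3) Taking $K=Q$ gives the inequality. Equality means that, for each $u$, the product $\kappa=p\times q$ attains the maximum in $\psi$. This point is in the relative interior of the polytope of couplings, and the derivative of $I_{\kappa}(X;Y)$ along the polytope vanishes there. By concavity it is a maximizer iff $\mathbb{E}_{\kappa}\log\pi$ is constant on the polytope. That holds iff $\log\pi(x,y)$ has the form $f(x)+g(y)$ on the rectangle.
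\end{proof}

\section{Bounds on Excess Information}
We begin with a one-shot achievability bound for an arbitrary channel $Q_{Z|U}$. The codeword distribution $Q_U$ induces an output $Q_Z$, which may differ from the target.

\begin{thm}\label{thm_ach}
Fix $\pi_Z$ and $Q_UQ_{Z|U}$ with $Q_Z\ll\pi_Z$. Draw $c_1,\dots,c_L$ independently from $Q_U$, and let $P_{\mb{c}}:=\frac1L\sum_{l}Q_{Z|U=c_l}$. Let $N\ge1$ and $0<\delta\le1$. With probability at least $1-|\mc{Z}|\exp(-\delta^2N/3)$, the following hold. For all $\gamma,\sigma>0$,
\begin{align}
E_{(1+\delta)\gamma+\sigma}(P_{\mb{c}}\|\pi_Z)&\le(1+\delta)E_{\gamma}(Q_Z\|\pi_Z)\nonumber\\
&\quad+\frac1L\sum_{l=1}^LE_{\frac{L\sigma}{2N}}(Q_{Z|U=c_l}\|\pi_Z),\label{e_ach}
\end{align}
and, with $d:=\max_{u:Q_U(u)>0}D_{\alpha}(Q_{Z|U=u}\|\pi_Z)$,
\begin{align}\label{e_norm}
\|P_{\mb{c}}\|_{\alpha}\le(1+\delta)\|Q_Z\|_{\alpha}+\Big(\frac{2Ne^{d}}{L}\Big)^{1/\beta}.
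\end{align}
\end{thm}
\begin{proof}
Points with $Q_Z(z)=0$ receive no mass and may be ignored. For the others put $b_z:=LQ_Z(z)/N$ and
\begin{align}
S_z:=\sum_{l=1}^L\min\{1,\,Q_{Z|U}(z|c_l)/b_z\}.
\end{align}
The terms are independent and lie in $[0,1]$, and $\mathbb{E}S_z\le N$. By the Chernoff and union bounds, with the stated probability $S_z\le(1+\delta)N$ for every $z$. Assume this event.

The set $A_z:=\{l:Q_{Z|U}(z|c_l)>b_z\}$ then has at most $2N$ elements. The indices outside it contribute at most $b_zS_z/L$ to $P_{\mb{c}}(z)$. Hence
\begin{align}\label{e_split}
P_{\mb{c}}\le(1+\delta)Q_Z+B,
\end{align}
where $B(z):=\frac1L\sum_{l\in A_z}Q_{Z|U}(z|c_l)$. Since $|A_z|\le2N$,
\begin{align*}
[B(z)-\sigma\pi_Z(z)]^+\le\frac1L\sum_{l}\Big[Q_{Z|U}(z|c_l)-\frac{L\sigma}{2N}\pi_Z(z)\Big]^+.
\end{align*}
Summing over $z$ gives
\begin{align}\label{e_B}
E_{\sigma}(B\|\pi_Z)\le\frac1L\sum_{l}E_{\frac{L\sigma}{2N}}(Q_{Z|U=c_l}\|\pi_Z),
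\end{align}
which together with \eqref{e_split} proves \eqref{e_ach}.

For finite $\alpha$, integrating \eqref{e_B} as in \eqref{e_int} yields $\|B\|_{\alpha}^{\alpha}\le(2Ne^d/L)^{\alpha-1}$. For $\alpha=\infty$, the right side of \eqref{e_B} vanishes at $\sigma=2Ne^d/L$. In both cases $\|B\|_{\alpha}\le(2Ne^d/L)^{1/\beta}$, and \eqref{e_norm} follows from \eqref{e_split} by the triangle inequality.
\end{proof}

\begin{rem}
The two terms in \eqref{e_ach} correspond to the first two terms of the one-shot bound in \cite{lcv}. That bound has further remainder terms, which we remove by pointwise concentration, as in \cite{cuff_hp}\cite{yt_exact}. For a single memoryless channel, R\'enyi resolvability of all orders is treated in \cite{yu}.
\end{rem}

We turn to the converse, in which the index need not be equiprobable.

\begin{thm}\label{thm_conv}
Let $P=P_MP_{X^n|M}P_{Y^n|M}$ with $P_{X^nY^n}\ll\pi^{\otimes n}$. Let $T$ be uniform on $\{1,\dots,n\}$ and independent of $(M,X^n,Y^n)$. Put
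\begin{align}\label{e_U}
U:=(T,M,X^{T-1},Y_{T+1}^n),
\end{align}
and let $Q$ be the distribution of $(U,X_T,Y_T)$. Then $Q\in\mc{M}$,
\begin{align}
H(X^n|M)&=nH_Q(X|U),\nonumber\\
H(Y^n|M)&=nH_Q(Y|U),\label{e_ent}
\end{align}
and
\begin{align}\label{e_conv}
\frac1nD_{\alpha}(P_{X^nY^n}\|\pi^{\otimes n})\ge F_{\alpha}\Big(Q,\frac{H(M)}{n}\Big).
\end{align}
\end{thm}
\begin{proof}
Write $u_i=(i,m,x^{i-1},y_{i+1}^n)$. Since $X^n$ and $Y^n$ are independent given $M$,
\begin{align*}
Q(x_i,y_i|u_i)=P(x_i|m,x^{i-1})\,P(y_i|m,y_{i+1}^n).
\end{align*}
Thus $Q\in\mc{M}$. The chain rule, taken forward for $X^n$ and backward for $Y^n$, gives \eqref{e_ent}.

\emph{Step 1: lifting a coupling.} Fix $K\in\mc{C}(Q)$ and let $k:=K/Q$ on the support of $Q$. The marginal constraints on $K$ say that
\begin{align}
\sum_{y}Q(y|u)k(u,x,y)&=1\quad\text{if }Q(u,x)>0,\label{e_sumy}\\
\sum_{x}Q(x|u)k(u,x,y)&=1\quad\text{if }Q(u,y)>0.\label{e_sumx}
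\end{align}
Let $k_i:=k(u_i,x_i,y_i)$, which depends only on $(m,x^i,y_i^n)$. On the support of $P$ define
\begin{align}
&\hat{K}(m,x^n,y^n):=P(m,x^n,y^n)\prod_{i=1}^nk_i\nonumber\\
&\quad=P(m)\prod_{i=1}^nP(x_i|m,x^{i-1})P(y_i|m,y_{i+1}^n)\,k_i.\label{e_lift}
\end{align}

The variable $y_1$ occurs in \eqref{e_lift} only through $P(y_1|m,y_2^n)k_1$. By \eqref{e_sumy}, summing over $y_1$ deletes this factor. After that $y_2$ occurs only through $P(y_2|m,y_3^n)k_2$, and so on. Summing over $y_1,\dots,y_n$ in this order gives $\hat{K}_{MX^n}=P_{MX^n}$. Likewise, summing over $x_n,\dots,x_1$ and using \eqref{e_sumx} gives $\hat{K}_{MY^n}=P_{MY^n}$. In particular $\hat{K}$ is a probability distribution.

Now fix $i$. Sum over $y_1,\dots,y_{i-1}$, which deletes $k_1,\dots,k_{i-1}$. Then sum over $x_n,\dots,x_{i+1}$, which deletes $k_n,\dots,k_{i+1}$. The factor $k_i$ involves none of these variables, so
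\begin{align}
\hat{K}(m,x^i,y_i^n)=P(m,x^i,y_i^n)\,k_i.
\end{align}
Hence under $\hat{K}$, with $T$ again uniform and independent, $(U,X_T,Y_T)$ has distribution $Qk=K$. Consequently
\begin{align}
D(\hat{K}\|P)&=\sum_{i=1}^n\mathbb{E}_{\hat{K}}\log k_i=nD(K\|Q),\label{e_l1}\\
\mathbb{E}_{\hat{K}}\log\frac{1}{\pi^{\otimes n}}&=n\,\mathbb{E}_K\log\frac1{\pi},\label{e_l2}\\
D(\hat{K}_{X^nY^n}\|\pi^{\otimes n})&\ge nD(K_{XY}\|\pi),\label{e_l3}
\end{align}
where \eqref{e_l3} uses \eqref{e_l2} and the subadditivity and concavity of entropy.

\emph{Step 2: change of measure.} Let $\imath:=\log(P_{X^nY^n}/\pi^{\otimes n})$, evaluated at $(X^n,Y^n)$. We claim that
\begin{align}\label{e_com}
D_{\alpha}(P_{X^nY^n}\|\pi^{\otimes n})\ge\mathbb{E}_{\hat{K}}[\imath]-\lambda D(\hat{K}\|P).
\end{align}
For finite $\alpha$ the left side is $\lambda\log\mathbb{E}_P[e^{\imath/\lambda}]$, and \eqref{e_com} is Jensen's inequality. For $\alpha=\infty$ it is the largest value of $\imath$ on the support of $P$, and $\hat{K}\ll P$.

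We bound $\mathbb{E}_{\hat{K}}[\imath]$ in two ways. By data processing, \eqref{e_l1} and \eqref{e_l3},
\begin{align}
\mathbb{E}_{\hat{K}}[\imath]&=D(\hat{K}_{X^nY^n}\|\pi^{\otimes n})-D(\hat{K}_{X^nY^n}\|P_{X^nY^n})\nonumber\\
&\ge nD(K_{XY}\|\pi)-nD(K\|Q).\label{e_way1}
\end{align}
Next, $P(x^n,y^n)\ge P(m)P(x^n|m)P(y^n|m)$ for every $m$. The logarithm of each of these three factors has the same mean under $\hat{K}$ as under $P$. By \eqref{e_ent} and \eqref{e_l2},
\begin{align}
\mathbb{E}_{\hat{K}}[\imath]&\ge n\Big(\mathbb{E}_K\log\frac1{\pi}-H_Q(X|U)-H_Q(Y|U)\Big)\nonumber\\
&\quad-H(M).\label{e_way2}
\end{align}
Insert each bound in \eqref{e_com}, use \eqref{e_l1}, and maximize over $K$. The divergence is at least $n\Phi_{\alpha}(Q)$ and at least $n\Psi_{\alpha}(Q)-H(M)$. By \eqref{e_max} this is \eqref{e_conv}.
\end{proof}

\begin{rem}
Auxiliary variables of the form \eqref{e_U} are classical \cite{ck78}, as is coupling one coordinate at a time \cite{marton}. Evaluating the likelihood ratio under a coupling, as in \eqref{e_way2}, is the approach of \cite{yt_exact}\cite{yt_renyi}. There both sequences are read forward, so the coupling makes $X^{i-1}$ and $Y^{i-1}$ dependent in an uncontrolled way. The resulting lower bounds contain an extra minimization over couplings of two copies of $U$. Under \eqref{e_lift}, $X^{i-1}$ and $Y_{i+1}^n$ are independent given $M$ for every $i$, and that minimization does not arise.
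\end{rem}

We now combine the two theorems. An \emph{$(n,R)$-mixture} is an equally weighted average of at most $\exp(nR)$ distributions of the form $P_{X^n}\times P_{Y^n}$.

\begin{cor}\label{cor}
For every $R\ge0$ and $\alpha\in(1,\infty]$,
\begin{align}\label{e_main}
\lim_{n\to\infty}\frac1n\inf_{P}D_{\alpha}(P\|\pi^{\otimes n})=\inf_{Q\in\mc{M}}F_{\alpha}(Q,R),
\end{align}
where $P$ ranges over $(n,R)$-mixtures. Moreover, if $R>\Gamma_{\alpha}(\pi)$, there are $(n,R)$-mixtures with $D_{\alpha}(P\|\pi^{\otimes n})\to0$.
\end{cor}
\begin{proof}
The lower bound holds for each $n$ by Theorem~\ref{thm_conv}, since $H(M)\le nR$ and $F_{\alpha}$ is nonincreasing in the rate.

For achievability fix $Q\in\mc{M}$ and put $\epsilon_n=n^{-1/3}$. We use a truncated product distribution $\tilde{Q}$, as in \cite{yt_exact}. Draw $U^n$ from $Q_U^{\otimes n}$, conditioned on its type being within $\epsilon_n$ of $Q_U$ in $\ell_1$. Given $U^n$, draw $X^n$ from $Q_{X|U}^{\otimes n}$, conditioned on the type of $(U^n,X^n)$ being within $2\epsilon_n$ of $Q_{UX}$. Draw $Y^n$ in the same way, independently of $X^n$ given $U^n$. By Chebyshev's inequality each conditioning event has probability $1-o(1)$, uniformly over the admissible $u^n$. Hence
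\begin{align}
\tilde{Q}&\le(1+o(1))\,Q^{\otimes n},\nonumber\\
\tilde{Q}_{X^nY^n|U^n}&\le(1+o(1))\,Q_{XY|U}^{\otimes n}.\label{e_trunc}
\end{align}
Let $\mc{C}_n$ be the set of $K\ll Q$ whose $UX$ and $UY$ marginals are within $2\epsilon_n$ of those of $Q$. It contains every joint type that occurs under $\tilde{Q}$. The sets $\mc{C}_n$ are compact and decrease to $\mc{C}(Q)$, so the maximum of a continuous function over $\mc{C}_n$ converges to its maximum over $\mc{C}(Q)$.

Given an admissible $u^n$, the joint type $K$ has probability at most $\exp(-nD(K_{XY|U}\|Q_{XY|U}|K_U)+o(n))$. On this type, $\tilde{Q}_{X^nY^n|U^n}/\pi^{\otimes n}$ is at most $\exp(n\mathbb{E}_K\log(Q_{XY|U}/\pi)+o(n))$. There are polynomially many types, so
\begin{align}\label{e_d}
\max_{u^n}D_{\alpha}(\tilde{Q}_{X^nY^n|U^n=u^n}\|\pi^{\otimes n})\le n\Psi_{\alpha}(Q)+o(n).
\end{align}

Next write $\tilde{Q}_{X^nY^n}=\sum_K\tilde{Q}^K$, where $\tilde{Q}^K$ collects the triples of joint type $K$. By permutation invariance $\tilde{Q}^K$ is uniform on the type class of $K_{XY}$. Its mass is $a\le\exp(-nD(K\|Q)+o(n))$, whereas $\pi^{\otimes n}$ gives this class mass $b=\exp(-nD(K_{XY}\|\pi)+o(n))$. Thus $\|\tilde{Q}^K\|_{\alpha}=ab^{-1/\beta}$, and the triangle inequality gives
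\begin{align}\label{e_mean}
D_{\alpha}(\tilde{Q}_{X^nY^n}\|\pi^{\otimes n})\le n\Phi_{\alpha}(Q)+o(n).
\end{align}

Apply Theorem~\ref{thm_ach} to $\tilde{Q}$ with $Z=(X^n,Y^n)$ and
\begin{align}\label{e_par}
L=\lfloor\exp(nR)\rfloor,\quad N=n^2,\quad\delta=n^{-1/4}.
\end{align}
The failure probability is at most $\exp(O(n)-n^{3/2}/3)$, and $P_{\mb{c}}$ is an $(n,R)$-mixture. From \eqref{e_norm}, \eqref{e_d}, \eqref{e_mean} and \eqref{e_max} we get $D_{\alpha}(P_{\mb{c}}\|\pi^{\otimes n})\le nF_{\alpha}(Q,R)+o(n)$. This proves \eqref{e_main}.

Finally suppose $Q\in\mc{M}(\pi)$ and $R>\Psi_{\alpha}(Q)$. Then \eqref{e_trunc} gives $\|\tilde{Q}_{X^nY^n}\|_{\alpha}\le1+o(1)$, and the last term of \eqref{e_norm} is exponentially small. Hence $D_{\alpha}(P_{\mb{c}}\|\pi^{\otimes n})\to0$.
\end{proof}

For $\alpha=\infty$, \eqref{e_main} is the infimum of the exponents $E$ for which $E_{\exp(nE)}(P\|\pi^{\otimes n})$ can be made zero. The choice $K=Q$ in \eqref{e_F} returns the expression of \cite{lcv}. The other couplings account for the atypical joint types that two separated terminals cannot avoid.

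\section{Application to Common Information}
\begin{defn}
Let $G_n(\pi)$ be the infimum of $H(M)$ over Markov chains $X^n-M-Y^n$ with $(X^n,Y^n)\sim\pi^{\otimes n}$. The \emph{exact common information} \cite{kle} is $\bar{G}(\pi):=\lim_nG_n(\pi)/n$.

The \emph{R\'enyi common information} \cite{yt_renyi} $T_{\alpha}(\pi)$ is the infimum of the rates $R$ for which some $(n,R)$-mixtures satisfy $D_{\alpha}(P\|\pi^{\otimes n})\to0$. Its normalized version $\tilde{T}_{\alpha}(\pi)$ requires only $\frac1nD_{\alpha}(P\|\pi^{\otimes n})\to0$.
\end{defn}

\begin{thm}\label{thm_ci}
For every $\pi_{XY}$ on finite alphabets,
\begin{align}
\bar{G}(\pi)&=\Gamma_{\infty}(\pi),\label{e_exact}\\
T_{\alpha}(\pi)=\tilde{T}_{\alpha}(\pi)&=\Gamma_{\alpha}(\pi),\qquad\alpha\in(1,\infty].\label{e_renyi}
\end{align}
\end{thm}
\begin{proof}
Corollary~\ref{cor} gives $\tilde{T}_{\alpha}\le T_{\alpha}\le\Gamma_{\alpha}$. Suppose that the normalized divergence vanishes at rate $R$. By \eqref{e_main} and part 1 of Proposition~\ref{prop}, there are $Q^{(j)}\in\mc{M}$ with $D(Q^{(j)}_{XY}\|\pi)\to0$ and $\limsup_j\Psi_{\alpha}(Q^{(j)})\le R$. Part 2 then provides $Q\in\mc{M}(\pi)$ with $\Psi_{\alpha}(Q)\le R$. This proves \eqref{e_renyi}.

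For an exact scheme, the distribution $Q$ of Theorem~\ref{thm_conv} lies in $\mc{M}(\pi)$, and the left side of \eqref{e_conv} is zero. With $\alpha=\infty$ we obtain
\begin{align}\label{e_HM}
H(M)\ge n\Psi_{\infty}(Q)\ge n\Gamma_{\infty}(\pi).
\end{align}

For the reverse inequality we use the splitting argument of \cite{kle}\cite{vk}\cite{yt_exact}. If $R>\Gamma_{\infty}(\pi)$, Corollary~\ref{cor} gives $(n,R)$-mixtures with $P\le\gamma_n\pi^{\otimes n}$ and $\gamma_n\to1$. With probability $1/\gamma_n$ let $M$ be the index of the mixture. Otherwise let $M$ be a pair $(x^n,y^n)$ drawn in proportion to $\pi^{\otimes n}-P/\gamma_n$, and let the terminals output that pair. The output distribution is $\pi^{\otimes n}$, and
\begin{align*}
H(M)\le\log2+nR+(1-1/\gamma_n)\,n\log(|\mc{X}||\mc{Y}|),
\end{align*}
which is $nR+o(n)$.
\end{proof}

\begin{rem}
Let $X,Y$ be binary and $\pi$ strictly positive, with labels chosen so that $\theta:=\log\frac{\pi(0,0)\pi(1,1)}{\pi(0,1)\pi(1,0)}\ge0$. The maximizing coupling moves as much mass as possible off the diagonal, and \eqref{e_exact} becomes
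\begin{align*}
\bar{G}(\pi)=\min_{Q\in\mc{M}(\pi)}\Big\{I_Q(U;X,Y)+\theta\,\mathbb{E}\min_{a\in\{0,1\}}Q(a,a|U)\Big\}.
\end{align*}
This extends the doubly symmetric case solved in \cite{yt_exact}.
\end{rem}

Yu and Tan showed that the rank-one condition below suffices for $\bar{G}(\pi)=C(\pi)$ \cite{yt_exact}\cite{yt_book}. It is also necessary.

\begin{cor}
For each $\alpha\in(1,\infty]$ the following are equivalent:
\begin{enumerate}
\item $\bar{G}(\pi)=C(\pi)$;
\item $T_{\alpha}(\pi)=C(\pi)$;
\item for some minimizer $Q$ in \eqref{e_wyner}, $\pi$ has rank one on ${\rm supp}\,Q_{X|U=u}\times{\rm supp}\,Q_{Y|U=u}$ whenever $Q_U(u)>0$.
\end{enumerate}
If $\pi$ is strictly positive, they hold only when $X$ and $Y$ are independent.
\end{cor}
\begin{proof}
The minimum in \eqref{e_gamma} is attained, so the equivalence follows from Theorem~\ref{thm_ci} and part 3 of Proposition~\ref{prop}.

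Let $\pi$ be strictly positive. The maximum of $H_Q(X|U)+H_Q(Y|U)$ is a concave function of the prescribed marginal $Q_{XY}$, so it has a supporting hyperplane at $\pi$. That is, for some real function $g$,
\begin{align*}
H(p)+H(q)\le\sum_{x,y}p(x)q(y)g(x,y)\quad\text{for all }p,q,
\end{align*}
with equality at every component $(Q_{X|U=u},Q_{Y|U=u})$ of a minimizer in \eqref{e_wyner}. Entropy has infinite slope at the boundary of the simplex, so these components have full support. Condition 3 then says that $\pi$ itself has rank one.
\end{proof}

\section{Application to Exact Channel Synthesis}
Suppose now that $X^n\sim\pi_X^{\otimes n}$ is given to a sender. The sender and a receiver share an equiprobable random variable $S$, independent of $X^n$. The sender generates a message $J$ from $(X^n,S)$, and the receiver generates $Y^n$ from $(J,S)$. Both may use private randomness. The cost of communication is $H(J|S)$, which is within one bit of the least expected length of a prefix code for $J$ given $S$.

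\begin{defn}
The pair $(R,R_0)$ is \emph{achievable} if there are such schemes with $(X^n,Y^n)\sim\pi^{\otimes n}$ exactly, $\limsup_n\frac1nH(J|S)\le R$ and $\limsup_n\frac1nH(S)\le R_0$.
\end{defn}

\begin{thm}\label{thm_syn}
The closure of the set of achievable pairs consists of the $(R,R_0)\in[0,\infty)^2$ such that, for some $Q\in\mc{M}(\pi)$,
\begin{align}\label{e_reg}
\left\{
\begin{array}{l}
R\ge I_Q(U;X),\\
R+R_0\ge\Psi_{\infty}(Q).
\end{array}
\right.
\end{align}
\end{thm}
\begin{proof}[Proof of the Converse]
Apply Theorem~\ref{thm_conv} with $M=(J,S)$. Then $Q\in\mc{M}(\pi)$, and \eqref{e_HM} gives $H(J|S)+H(S)\ge n\Psi_{\infty}(Q)$. For the same $Q$, the independence of $S$ and $X^n$ together with \eqref{e_ent} gives
\begin{align*}
H(J|S)\ge I(X^n;J|S)=I(X^n;M)=nI_Q(U;X).
\end{align*}
The region \eqref{e_reg} is closed by part 2 of Proposition~\ref{prop}.
\end{proof}
\begin{proof}[Proof of Achievability]
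Let both inequalities in \eqref{e_reg} be strict. Put $L_0=\lfloor\exp(nR_0)\rfloor$ and $L_1=\lfloor\exp(nR)\rfloor$. With $\tilde{Q}$ as in the proof of Corollary~\ref{cor}, draw independent codewords $c_{sj}$, $s\le L_0$, $j\le L_1$, from $\tilde{Q}_{U^n}$.

Use Theorem~\ref{thm_ach} with $\alpha=\infty$ and with $N,\delta$ as in \eqref{e_par}. Apply it once to the whole codebook with target $\pi^{\otimes n}$, and once to each row $s$ with $Z=X^n$ and target $\pi_X^{\otimes n}$. For a row, $d\le nI_Q(U;X)+o(n)$ because the type of $(U^n,X^n)$ is within $2\epsilon_n$ of $Q_{UX}$. The sum of the $L_0+1$ failure probabilities tends to zero. By \eqref{e_norm} and \eqref{e_trunc}, there are codebooks and $\gamma_n\to1$ with
\begin{align}
P_{\mb{c}}&\le\gamma_n\pi^{\otimes n},\label{e_all}\\
\frac1{L_1}\sum_j\tilde{Q}_{X^n|U^n=c_{sj}}&\le\gamma_n\pi_X^{\otimes n}\quad\text{for every }s.\label{e_row}
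\end{align}

The sender uses a likelihood encoder, as in \cite{cuff}\cite{lcv}, scaled down by $\gamma_n$. Given $(x^n,s)$ it sends $j$ with probability
\begin{align}
\frac{\tilde{Q}_{X^n|U^n}(x^n|c_{sj})}{\gamma_nL_1\pi_X^{\otimes n}(x^n)},
\end{align}
and the receiver then draws $Y^n$ from $\tilde{Q}_{Y^n|U^n=c_{sj}}$. By \eqref{e_row} these probabilities sum to at most one. This branch contributes $P_{\mb{c}}/\gamma_n$ to the distribution of $(X^n,Y^n)$.

The remainder $\rho:=\pi^{\otimes n}-P_{\mb{c}}/\gamma_n$ is nonnegative by \eqref{e_all}. Its $X^n$-marginal at $x^n$ is the probability that $X^n=x^n$ and no $j$ is sent. In that event the sender draws $y^n$ in proportion to $\rho(x^n,\cdot)$ and sends it for the receiver to output. The synthesis is exact, and
\begin{align*}
H(J|S)\le\log2+nR+(1-1/\gamma_n)\,n\log|\mc{Y}|,
\end{align*}
which is $nR+o(n)$.
\end{proof}

\begin{rem}
The region \eqref{e_reg} is the inner bound of \cite{yt_syn}. For synthesis in total variation, the region has $I_Q(U;X,Y)$ in place of $\Psi_{\infty}(Q)$ \cite{cuff}. Exactness therefore changes only the constraint on the sum rate.
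\end{rem}

\section{Discussion}
Controlling $E_{\gamma}$ at all thresholds lets one codebook construction serve every R\'enyi order above one, as well as exact synthesis, and the coupling \eqref{e_lift} shows that this construction is optimal. The formulas in Theorems~\ref{thm_ci} and~\ref{thm_syn} are finite-dimensional optimizations by Proposition~\ref{prop}. We have not bounded the alphabet of $U$ in \eqref{e_main} at rates below $\Gamma_{\alpha}(\pi)$, and we have not treated infinite source alphabets.

The converse is specific to two terminals. It uses two orderings of the coordinates in which the predecessors of each coordinate form disjoint sets, and three orderings cannot have this property pairwise. Whether the analogue of \eqref{e_exact} holds for three or more terminals is not decided by this argument.

\end{document}
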